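# The Steklov spectrum detects neither genus nor orbifold singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $n\ge3$ we construct one sequence that is the Steklov spectrum of a smooth metric on every compact connected $n$-orbifold bounded by a torus. We construct one sequence that is the Steklov spectrum of a surface of every positive genus. We also construct uncountably many non-congruent, mutually isospectral, smooth convex plane domains.

## 1. Introduction

The Steklov spectrum $0=\lambda_0<\lambda_1\le\cdots$ of a compact connected Riemannian manifold or orbifold with boundary is the spectrum of its Dirichlet-to-Neumann (DN) operator $\Lambda$. Changes away from the boundary alter $\Lambda$ only by a smoothing operator. Eigenvalue asymptotics therefore cannot see the interior, and the question is whether the exact spectrum can.

### Previous results

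* **Singularities.** Arias-Marco et al. [1] proved that in dimension two the spectrum detects boundary singularities but not interior cone points. Their cones are conformal to discs. The higher-dimensional problems for boundary and interior singularities are Open Questions 8.17 and 8.18 in the survey [4] (arXiv numbering).
* **Topology.** The spectrum of a surface determines the number and lengths of its boundary components [7]. For an annulus it determines the conformal class [12]. The genus cannot be recovered from asymptotics [15], but to my knowledge no isospectral orientable surfaces of different genus were known. In dimension at least three, finitely many eigenvalues can be prescribed [11], and exactly isospectral examples come from Sunada's method and torus actions [8].
* **Plane domains.** Isospectral families of smooth simply connected plane domains are precompact in $C^\infty$ [13]. Hu, Shi and Tang [10] recently used Sunada's method to construct isospectral *pairs* of strictly convex domains with analytic boundary. To my knowledge no infinite family was known.

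### New results

**Theorem 1.** For each $n\ge3$ there is a sequence $\Sigma_n$ with the following property. Every compact connected $n$-orbifold whose boundary is a torus $T^{n-1}$ of regular points has a smooth Riemannian metric with Steklov spectrum exactly $\Sigma_n$.

For example, the solid torus is isospectral to its connected sum with any closed orbifold, including one with isolated cone points. All knot exteriors carry mutually isospectral metrics.

**Theorem 2.** There is a sequence $\Sigma_2$ such that, for every $g\ge1$, the compact orientable surface of genus $g$ with one boundary component has a smooth metric with Steklov spectrum $\Sigma_2$.

Genus zero cannot be included, by Lemma 7.

**Theorem 3.** There are continuum many pairwise non-congruent, strictly convex plane domains with $C^\infty$ boundary that all have the same Steklov spectrum.

**Theorem 4.** For each $n\ge3$, the Euclidean unit ball is Steklov isospectral to a flat orbifold with singular points on its boundary.

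Theorems 1 and 4 answer both questions of [4] negatively. Theorem 4 is elementary, and its orbifold has mirrors. The corresponding question for the Laplacian on closed orbifolds is not settled here.

### Method

Dai and Yu [6] compare the conical and orbifold Laplacians in two steps. They estimate an explicit Green operator by separation of variables. They then reduce the difference between the two problems to a term on a cross-section, which disappears as the cross-section shrinks to the singular point.

Our argument resembles this scheme, but concerns spaces with different interiors. The cross-section term $R$ can now only be made small, so we cancel its effect on the spectrum. An oscillating metric near the boundary converts a small part of each Fourier mode into the two lowest nonconstant modes. The interior reflects these two modes into one another, and their interference shifts the original eigenvalue. The phases and amplitudes of the oscillations give enough independent controls to prescribe every eigenvalue.

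## 2. Fillings

Put $d=n-1\ge1$. Fix a flat $d$-torus $\mathbb T$ with characters $e_\xi=e^{i\xi\cdot x}$, $\xi\in L$. We require that a shortest nonzero vector $\omega\in L$ has length $1$. We also require that, for some $c_0>0$ and $N_0\ge2$, the intervals
$$I_\xi=[\,|\xi|-\delta_\xi,\ |\xi|+\delta_\xi\,],\qquad \delta_\xi=c_0(1+|\xi|)^{-N_0},$$
are disjoint for distinct pairs $\pm\xi$.

For $d=1$ take $L=\mathbb Z$. In general, take a Gram matrix whose entries $g_{ij}$, $i\le j$, are algebraic and linearly independent over $\mathbb Q$, apply Liouville's inequality, and rescale.

All integrals are divided by $\operatorname{vol}\mathbb T$. Let $|D|e_\xi=|\xi|e_\xi$. Let $P_c,P_s$ be the orthogonal projections onto $\cos(\omega\cdot x)$ and $\sin(\omega\cdot x)$. Put $M=P_c-P_s$, so that $Me_{\pm\omega}=e_{\mp\omega}$.

We describe a metric by its conductivity $A=\sqrt{\det g}\,g^{-1}$. For $n\ge3$, every positive conductivity comes from a unique metric. For $n=2$, conductivities of determinant one correspond to conformal classes.

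A *filling* is a compact connected Riemannian orbifold $Y$ with boundary $\mathbb T$ and product collar $\mathbb T\times[0,\frac12]$. Put $R_Y=\Lambda_Y-|D|$. The Dirichlet principle gives
$$|D|\tanh(|D|/2)\le\Lambda_Y\le|D|\coth(|D|/2).\tag{1}$$
Hence $R_Y=K^{1/2}SK^{1/2}$ with $\|S\|\le1$, for a fixed compact operator $K$. All $R_Y$ therefore lie in a norm-compact set, and convergence of their quadratic forms on trigonometric polynomials implies norm convergence.

The first lemma resembles the shrinking step in [6]. In it we allow measurable, uniformly elliptic conductivities.

**Lemma 1.** Let $Z\subset Y$ be a finite, possibly empty, set outside the collar. Let $Y_j$ be obtained by replacing balls about $Z$, of radii tending to zero, by arbitrary pieces. Suppose that outside these balls the conductivities of $Y_j$ are uniformly comparable to that of $Y$ and converge to it almost everywhere. Then $\|R_{Y_j}-R_Y\|\to0$.

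*Proof.* Since $n\ge2$, there are cutoffs $0\le\chi_i\le1$ that vanish near $Z$, equal $1$ outside shrinking neighbourhoods of $Z$, and satisfy $\int|\nabla\chi_i|^2\to0$. Let $u,u_j$ be the harmonic extensions to $Y,Y_j$ of a trigonometric polynomial $f$. They are bounded by $\max|f|$.

Testing with $\chi_iu$ gives $\limsup\langle\Lambda_{Y_j}f,f\rangle\le\langle\Lambda_Yf,f\rangle$. Conversely, any weak $H^1_{\rm loc}(Y\setminus Z)$ limit of the $u_j$ is bounded and has finite energy. The cutoffs show that it belongs to $H^1(Y)$. Lower semicontinuity gives the opposite inequality for the lower limit. ∎

Consider a cylinder of length $\ell$ whose far end carries the form $|D|+t_1P_c+t_2P_s$. Separation of variables shows that its DN operator at the near end is $|D|+\vartheta_\ell(t_1)P_c+\vartheta_\ell(t_2)P_s$, where
$$\frac{\vartheta_\ell(t)}{2+\vartheta_\ell(t)}=e^{-2\ell}\frac{t}{2+t}.\tag{2}$$

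The next lemma produces nonlocal forms from conducting tubes, an idea found in [3, 5].

**Lemma 2.** Let $n\ge3$. There is $t_0>0$, depending only on $\mathbb T$, with the following property. For every orbifold $X$ as in Theorem 1 and every $\epsilon>0$, there is a continuous family of smooth fillings $Y_t\cong X$, $t\in[-t_0,t_0]^2$, with
$$\|R_{Y_t}-t_1P_c-t_2P_s\|<\epsilon .$$

*Proof.* Write $X=(\mathbb T\times[0,1])\cup X'$, with the product metric on the cylinder. By (2), it suffices to approximate the problem in which $X'$ is replaced by the form $|D|+t_1'P_c+t_2'P_s$, for small $t'$.

We do this in four steps. In each, the minimal energy with given boundary data is concave in $t'$, so pointwise convergence in $t'$ is locally uniform. The bounds (1) hold throughout and give norm convergence.

*Step 1.* Replace $|D|$ at the far end by $(1-e^{-\alpha|D|})/\alpha$. These forms increase to $|D|$ as $\alpha\downarrow0$, so the minima converge. The new form is $\frac12\iint j(x,y)|u(x)-u(y)|^2$, where
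$$j=\alpha^{-1}\mathcal P_\alpha(x-y)-2t_1'\cos(\omega\cdot x)\cos(\omega\cdot y)-2t_2'\sin(\omega\cdot x)\sin(\omega\cdot y)$$
and $\mathcal P_\alpha$ is the periodized Poisson kernel. Since $\mathcal P_\alpha\ge c\alpha$ for $\alpha\le1$, we have $j>0$ for $t'$ in a fixed neighbourhood of $0$.

*Step 2.* Divide $\mathbb T$ into $l^d$ congruent parallelepipeds $C_a$ with centres $x_a$. Divide each $C_a$ in the same way into $l^d$ cells $C_{ab}$. Let $D_{ab}\Subset C_{ab}$ be congruent balls occupying a fixed fraction $\nu$ of the volume. For any isometries $\iota_{ab}:D_{ab}\to D_{ba}$, consider the form
$$\sum_{a<b}\frac{j(x_a,x_b)}{\nu}\int_{D_{ab}}|u-u\circ\iota_{ab}|^2 .$$
These forms are uniformly bounded on $L^2$. As $l\to\infty$ they converge to the form of Step 1 on continuous functions, hence uniformly on compact subsets of $L^2$. The trace map from $H^1$ to $L^2$ is compact, so the minima converge.

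*Step 3.* The regular part of $X'$ is connected and has dimension at least three. It therefore contains disjoint tubes $D_{ab}\times[0,1]$ joining $D_{ab}$ to $D_{ba}$, for suitable isometries $\iota_{ab}$. Give each tube the energy $\nu^{-1}j(x_a,x_b)\iint|\partial_zu|^2\,dx\,dz$, where $z\in[0,1]$. Add $\alpha'$ times a fixed smooth conductivity on $X'$.

As $\alpha'\downarrow0$, the minima decrease to those of Step 2. The lower bound is Cauchy–Schwarz along the tubes. The upper bound follows by interpolating linearly along them.

*Step 4.* Smooth the conductivity by interpolating with a fixed smooth one in a thin neighbourhood of its discontinuities. Lemma 1 applies with $Z=\emptyset$. ∎

## 3. Controlling the spectrum from a collar

In this section $n\ge2$ and $h>0$ is small. Constants $c,C,N$, and those implicit in $O(\cdot)$, depend only on $\mathbb T$ and the function $\psi$ below. For $\xi,\eta,\zeta\in L$ we write
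$$\sigma=|\xi|,\qquad r=|\eta|,\qquad k=|\zeta|,\qquad w=e^{-2\sqrt\sigma}.$$

### 3.1 The metrics

The parameters are $b_\eta=b_{-\eta}\in[-1,1]$ for $\eta\ne0$, and $\tau_\xi=\tau_{-\xi}\in[-1,1]$ for $|\xi|>1$. They carry the product topology.

Choose real phases, continuous in $\tau$, such that
$$\varphi_{-\eta}=-\varphi_\eta,\qquad \cos(\varphi_{\xi+\omega}-\varphi_{\xi-\omega})=\tau_\xi,\qquad \varphi_{4\omega}=\pi/2.\tag{3}$$
To do so, join $\xi-\omega$ to $\xi+\omega$ whenever $|\xi|>1$. The components of this graph on $L\setminus\{0\}$ are paths, and none is invariant under negation. In one component of each opposite pair, assign the phase $\pi/2$ to a root and use the increments $\arccos\tau_\xi$. Take $4\omega$ as one of the roots, and extend oddly.

Fix $0\le\psi\in C_c^\infty(0,1)$ with integral $1$. On $\Omega=\mathbb T\times[0,3]$, with coordinates $(x,s)$, put
$$p_r(s)=e^{-\sqrt r}\psi(rs-\sqrt r),\qquad z_\eta=(1+h^7e^{-\sqrt r/2}b_\eta)e^{i\varphi_\eta},$$
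$$q=h^8\sum_{\eta\ne0}z_\eta\, p_r(s)e_\eta(x),\qquad A=e^{q\Theta},\qquad \Theta=\operatorname{diag}(-I_d,1).$$
The support of $p_r$ has length at most $1/r$ and lies in $[r^{-1/2},2r^{-1/2}]$. Hence $q$ is real and smooth, vanishes for $s\ge2$, and satisfies
$$|\partial^\alpha q|\le C_\alpha h^8e^{-0.9/s}.\tag{4}$$
When $n=2$ we have $\det A=1$. In all dimensions, therefore, $A$ defines a smooth metric with boundary $\mathbb T$ at $s=0$.

Attach a filling at $s=3$. We assume that its operator $R=R_Y$ satisfies
$$\|R-h^6M\|\le h^7,\qquad |\langle Re_\xi,e_\xi\rangle|\le h^{24},\qquad \|Re_\xi-\beta_\xi e_{-\xi}\|\le h^{16}\tag{H}$$
for all $|\xi|>1$. Here $\beta_\xi$ is real, $|\beta_\xi|\le2h^{12}$, and $\beta_\xi=0$ unless $\xi=\pm2\omega$.

### 3.2 Reduction to $2\times2$ matrices

For $u\in H^1(\Omega)$, let $u_0,u_3$ be its traces. Put $\mathcal H=L^2(\Omega;\mathbb C^n)\oplus L^2(\mathbb T)$ and $m=N_0+2d+4$. Define
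$$E(u,v)=\int_\Omega\nabla u\cdot\nabla\bar v+\langle|D|u_3,v_3\rangle,$$
$$Ju=(s^m\nabla u,\,u_3)\in\mathcal H,\qquad V=s^{-2m}(A-I)\oplus R.$$
The Steklov eigenvalues of $\Omega\cup Y$ are the numbers $\mu$ for which
$$E(u,v)+\langle VJu,Jv\rangle=\mu\langle u_0,v_0\rangle\quad\text{for all }v\tag{5}$$
has a nonzero solution. By (4) and (H), $V=0\oplus h^6M+O(h^7)$.

Let $U_\zeta=e_\zeta e^{-ks}$, so that $E(U_\zeta,v)=k\langle e_\zeta,v_0\rangle$. Define $P:L^2(\mathbb T)\to\mathcal H$ by $Pe_\zeta=JU_\zeta$. These vectors are mutually orthogonal, and
$$\|Pe_\zeta\|\le C(1+k)^{1/2-m}.\tag{6}$$
For $f\in\mathcal H$, let $v$ satisfy $v_0=0$ and $E(v,v')=\langle f,Jv'\rangle$ whenever $v'_0=0$. Put $G_Df=Jv$. Solving the Dirichlet problem gives
$$\Lambda=|D|+P^*V(1+G_DV)^{-1}P.\tag{7}$$
In particular, each eigenvalue is a Lipschitz function of $V$.

For $|\xi|>1$ and $\mu\in I_\xi$, define
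$$G=G_D+\sum_{\zeta\ne\pm\xi}\frac{\langle\,\cdot\,,Pe_\zeta\rangle Pe_\zeta}{k-\mu},\qquad W=V(1+GV)^{-1}.$$
The operator $G$ is self-adjoint and commutes with translations and complex conjugation. By (6) and $|k-\mu|\ge\delta_\zeta$,
$$\|G\|+\|\partial_\mu G\|\le C.\tag{8}$$
Put
$$a_\xi(\mu)=\langle WPe_\xi,Pe_\xi\rangle,\qquad o_\xi(\mu)=\langle WPe_\xi,Pe_{-\xi}\rangle.$$

**Lemma 3.** For small $h$, the spectrum consists of $0$ and exactly two eigenvalues, counted with multiplicity, in each $I_\xi$ with $\xi\ne0$. For $|\xi|>1$, a number $\mu\in I_\xi$ is an eigenvalue if and only if
$$\mu-\sigma=a_\xi(\mu)\pm|o_\xi(\mu)|.$$

*Proof.* Suppose $\mu$ lies in the interior of no $I_\zeta$. The operator $\widetilde G$, defined like $G$ but with no terms omitted, is uniformly bounded. Equation (5) gives $(1+\widetilde GV)Ju=0$, so $u=0$. The same holds with $V$ replaced by $tV$, $0\le t\le1$. Continuity in $t$ gives the count.

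Now let $\mu\in I_\xi$. Write $u=U+v$, with $U\in\operatorname{span}(U_{\pm\xi})$ and $v_0\perp e_{\pm\xi}$. Testing (5) against functions of the second kind gives $Ju=(1+GV)^{-1}JU$. Testing against $U_{\pm\xi}$ then gives a Hermitian $2\times2$ system. Its diagonal entries both equal $\sigma-\mu+a_\xi$, and its off-diagonal entries have modulus $|o_\xi|$. ∎

Suppose in addition that $\|R-t_1P_c-t_2P_s\|\le h^8$. Comparing (7) with the case $V=0\oplus(t_1P_c+t_2P_s)$ gives
$$\lambda_2=1+\vartheta_3(t_1)+O(h^8),\qquad \lambda_1=1+\vartheta_3(t_2)+O(h^8).\tag{9}$$

### 3.3 Green operator estimates

Fix $|\xi|>1$ and $\mu\in I_\xi$. Put
$$F_\eta=p_re_\eta\Theta\nabla U_\xi,\qquad f_\eta=(s^{-m}F_\eta,0),\qquad f=\sum_{\eta\ne0}z_\eta f_\eta .$$
Both $f_\eta$ and $Gf_\eta$ have the single frequency $\zeta=\xi+\eta$.

**Lemma 4.**

1. $\sum\|f_\eta\|^2\le C\sigma^Nw^2$ and $\sum e^{-\sqrt r/2}\|f_\eta\|^2\le Cw^2$.
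2. $\sum\|Gf_\eta\|\le Cw$.
3. The second component of $Gf_\eta$ is $\gamma_\zeta e_\zeta$ with $\gamma_\zeta$ real, and $cw\le-\gamma_{\pm\omega}\le Cw$.

It is essential that parts 2 and 3 contain no power of $\sigma$.

*Proof.* **Part 1.** We have $\|f_\eta\|\le Cr^{m/2}\sigma e^{-\sqrt r-\sigma/\sqrt r}$. For fixed $a>0$ and $j\ge0$,
$$\sum_\eta r^je^{-a\sqrt r-\sigma/\sqrt r}\le C\sigma^{j+d}e^{-2\sqrt{a\sigma}}.$$
Indeed, use the arithmetic–geometric mean inequality for $r\le16\sigma/a$, and $a\sqrt r/2\ge2\sqrt{a\sigma}$ for larger $r$. The cases $a=1$ and $a=5/4$ give the two claims.

**Part 2.** We have $\sqrt r+\sigma/\sqrt r=2\sqrt\sigma+\sqrt r\,(1-\sqrt{\sigma/r})^2$ and $r\ge1$. Thus $(\sigma/r)e^{-\sqrt r-\sigma/\sqrt r}\le Cw$, and
$$\int|F_\eta|\,ds\le Cw,\qquad \|F_\eta\|_{L^2}\le Cr^{1/2}w.$$
For a real function $y(s)$,
$$\langle f_\eta,J(e_\zeta y)\rangle=-\int p_re^{-\sigma s}\,(\xi\cdot\zeta\,y+\sigma y')\,ds.\tag{10}$$
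Taking $y=e^{-ks}$ and using (6) gives
$$\|(G-G_D)f_\eta\|\le Cw(1+k)^{3/2+N_0-m}.$$

Write $G_Df_\eta=Jv$. The energy estimate gives $\|\nabla v\|\le\|F_\eta\|$. So the region $s\le3r^{-1/2}$ contributes at most $Cwr^{(1-m)/2}$ to $\|s^m\nabla v\|$.

For $s\ge2r^{-1/2}$ we have $v=c_\zeta U_\zeta$. Testing with $y=\sinh(ks)/k$, interpreted as $s$ if $k=0$, shows that $c_\zeta$ equals (10) for this $y$. Hence $c_\zeta$ is real and $|c_\zeta|\le Cwe^{2k/\sqrt r}$. For $s\ge3r^{-1/2}$ it follows that
$$|v|+|\nabla v|\le Cw(1+k)e^{-ks/3}.$$
This region and the trace $v_3$ contribute at most $Cw(1+k)^{1/2-m}$. By the choice of $m$, all three bounds are summable over $\eta$, uniformly in $\xi$.

**Part 3.** Reality follows from (10) and the formula for $c_\zeta$. The upper bound follows from part 2.

For $\zeta=\pm\omega$ we have $Gf_\eta=Jv$, where $E(v,v')-\mu\langle v_0,v_0'\rangle=\langle f_\eta,Jv'\rangle$ for all $v'$. Take $v'=e_\zeta y$ with $y=\mu\sinh s-\cosh s$. Then
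$$y''=y,\qquad y'(0)+\mu y(0)=0,\qquad y'\pm y=(\mu\mp1)e^{\pm s}.$$
Integration by parts shows that the left side equals $(\mu-1)e^3\gamma_\zeta$. Since $\mu>1$, we also have $\xi\cdot\zeta\,y+\sigma y'\ge\sigma(\mu-1)e^{-3}$. Therefore
$$-\gamma_\zeta\ge e^{-6}\sigma\int p_re^{-\sigma s}ds\ge e^{-6}\,\frac\sigma r\,e^{-\sqrt r-\sigma/\sqrt r-\sigma/r}\ge cw,$$
because $|r-\sigma|\le1$. ∎

### 3.4 The matrix entries

Define
$$S_\xi(\mu)=\sum_\eta\Big(\tfrac12\|F_\eta\|^2-\langle Gf_\eta,f_\eta\rangle\Big),\qquad \Gamma_\xi(\mu)=2\gamma_\omega\gamma_{-\omega},$$
$$\kappa_\xi=2\sigma^2\int p_{2\sigma}e^{-2\sigma s}ds=\sigma e^{-2\sqrt{2\sigma}}\int\psi(u)e^{-u}du .$$
These quantities do not depend on $h,b,\tau$ or $R$. The function $S_\xi$ is continuous, $|S_\xi|\le C\sigma^Nw^2$, and $cw^2\le\Gamma_\xi\le Cw^2$.

**Lemma 5.** Uniformly in all parameters,
$$a_\xi=h^{16}S_\xi+h^{22}\Gamma_\xi\tau_\xi+O(h^{23}w^2),\tag{11}$$
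$$|o_\xi|=h^8\kappa_\xi+h^{15}\kappa_\xi e^{-\sqrt{2\sigma}/2}\,b_{2\xi}+O(h^{16}\sigma^Nw^2),\tag{12}$$
$$|\partial_\mu o_\xi|\le Ch^{16}\sigma^Nw^2.\tag{13}$$

*Proof.* We have $A-I=q\Theta+\frac12q^2I+O(|q|^3)$. By (4) and $a/s+\sigma s\ge2\sqrt{a\sigma}$,
$$\|s^{-m}q^2\nabla U_\xi\|\le Ch^{16}w,\qquad \int|q|^3|\nabla U_\xi|^2\le Ch^{24}w^2 .$$
Put $\Phi=VPe_\xi$. By (H),
$$\Phi=h^8f+g+O(h^{16}w),\qquad g=(0,\ \beta_\xi e^{-3\sigma}e_{-\xi}),\qquad \|g\|\le2h^{12}w.\tag{14}$$
In particular, $\|\Phi\|^2\le Ch^{16}\sigma^Nw^2$.

The identity $W=V-VGV+VGWGV$ gives
$$a_\xi=\langle\Phi,Pe_\xi\rangle-\langle G\Phi,\Phi\rangle+\langle WG\Phi,G\Phi\rangle .$$

*First term.* The function $q$ has mean zero in $x$, and $|\nabla U_\xi|$ does not depend on $x$. By Parseval's identity and (H), this term equals
$$\tfrac12h^{16}\sum|z_\eta|^2\|F_\eta\|^2+O(h^{24}w^2).$$

*Second term.* The number $\langle Gf,g\rangle=z_{-2\xi}\gamma_{-\xi}\beta_\xi e^{-3\sigma}$ has real part zero. Indeed, it vanishes unless $\xi=\pm2\omega$, and $z_{\pm4\omega}$ is imaginary. Orthogonality of frequencies, (14) and Lemma 4(2) now give
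$$\langle G\Phi,\Phi\rangle=h^{16}\sum|z_\eta|^2\langle Gf_\eta,f_\eta\rangle+O(h^{24}w^2).$$
By Lemma 4(1), replacing $|z_\eta|^2$ by $1$ in these first two terms costs $O(h^{23}w^2)$.

*Third term.* We have $G\Phi=h^8Gf+O(h^{12}w)$, $\|Gf\|\le Cw$ and $W=0\oplus h^6M+O(h^7)$. So this term equals
$$2h^{22}\gamma_\omega\gamma_{-\omega}\operatorname{Re}\big(z_{\omega-\xi}\,\overline{z_{-\omega-\xi}}\big)+O(h^{23}w^2).$$
By (3), the real part is $\tau_\xi+O(h^7)$. This proves (11).

The same identity for $W$ gives
$$o_\xi=\langle\Phi,Pe_{-\xi}\rangle+O(\|\Phi\|^2)=h^8\kappa_\xi z_{-2\xi}+\beta_\xi e^{-6\sigma}+O(h^{16}\sigma^Nw^2).\tag{15}$$
If $\beta_\xi\ne0$, then $\sigma=2$, the first term on the right is imaginary, and the second is real. The second then changes the modulus by $O(\beta_\xi^2/h^8)=O(h^{16})$. This proves (12).

Finally, $\partial_\mu W=-W(\partial_\mu G)W$ and $\|WPe_{\pm\xi}\|\le2\|\Phi\|$. Together with (8), this proves (13). ∎

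**Proposition 6.** For each sufficiently small $h$ there are distinct numbers $\mu_\xi^+,\mu_\xi^-\in I_\xi$, for $|\xi|>1$, that do not depend on $b,\tau,R$. There are also continuous real functions $B_\xi,T_\xi$ of $(b,\tau,R)$, defined whenever (H) holds, such that:

* $B_\xi$ has the sign of $b_{2\xi}$ when $b_{2\xi}=\pm1$;
* $T_\xi$ has the sign of $\tau_\xi$ when $\tau_\xi=\pm1$;
* if $B_\xi=T_\xi=0$, the eigenvalues in $I_\xi$ are exactly $\mu^+_\xi$ and $\mu_\xi^-$.

*Proof.* Work with one representative of each pair $\pm\xi$, and omit it from the notation. Both $\kappa$ and $S$ are $O(\delta_\xi)$. The intermediate value theorem therefore provides $\mu^\pm\in I_\xi$ with
$$\mu^\pm-\sigma-h^{16}S(\mu^\pm)=\pm h^8\kappa .$$
They are distinct because $\kappa>0$, and $|\mu^+-\mu^-|\le Ch^8\sigma^{-N}$.

Put $Q^\pm=a(\mu^\pm)\pm|o(\mu^\pm)|-(\mu^\pm-\sigma)$. By (11),
$$Q^\pm=h^{22}\Gamma(\mu^\pm)\tau_\xi\pm\big(|o(\mu^\pm)|-h^8\kappa\big)+O(h^{23}w^2).$$
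Let $B=Q^+-Q^-$ and $T=Q^++Q^-$. By (12) and (13),
$$B=2h^{15}\kappa e^{-\sqrt{2\sigma}/2}b_{2\xi}+O(h^{16}\sigma^Nw^2),$$
$$T=h^{22}\big(\Gamma(\mu^+)+\Gamma(\mu^-)\big)\tau_\xi+O(h^{23}w^2).$$
Since $\frac52\sqrt2<4$, we have $\kappa e^{-\sqrt{2\sigma}/2}\ge c\sigma^Nw^2$. Also $\Gamma\ge cw^2$. The sign conditions thus hold for all $\xi$ simultaneously once $h$ is small. The last assertion follows from Lemma 3. ∎

We solve these equations by the **Poincaré–Miranda principle**. Let $H_i$ be continuous functions on a countable product $\prod_i[-1,1]$, with $H_i$ having the sign of $x_i$ when $x_i=\pm1$. Then the $H_i$ have a common zero. Indeed, the map $x_i\mapsto\max(-1,\min(1,x_i-H_i(x)))$ has a fixed point by the Schauder–Tychonoff theorem, and the sign conditions force it to be a zero.

## 4. Proof of Theorem 1

Fix a small $h$, independently of $X$. For $y\in[-1,1]^2$ put
$$t_1=h^6+\tfrac12h^7y_1,\qquad t_2=-h^6+\tfrac12h^7y_2 .$$
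Lemma 2, with $\epsilon=h^{25}$, gives fillings $Y_t\cong X$ satisfying (H) with all $\beta_\xi=0$. By (9), the functions
$$H_1=\lambda_2-1-\vartheta_3(h^6),\qquad H_2=\lambda_1-1-\vartheta_3(-h^6)$$
have the signs of $y_1$ and $y_2$ on the corresponding faces.

Apply the Poincaré–Miranda principle to $H_1,H_2,B_\xi,T_\xi$ in the variables $y_1,y_2,b_{2\xi},\tau_\xi$, with the remaining $b_\eta$ equal to zero. At a common zero, $\Omega\cup Y_t\cong X$ has spectrum
$$\Sigma_n=\{0,\ 1+\vartheta_3(-h^6),\ 1+\vartheta_3(h^6)\}\cup\{\mu_\xi^\pm:|\xi|>1\}.$$
This sequence does not depend on $X$. ∎

## 5. Surfaces

Now $\mathbb T=\mathbb R/2\pi\mathbb Z$. We replace Lemma 2 by an explicit filling, and control $\lambda_1$ through a determinant.

### 5.1 The determinant

For a smooth compact connected surface with boundary $\mathbb T$, the operator $K=\Lambda-|D|$ is smoothing (see [7]). Put
$$\mathcal D=\sum_{j\ge1}\log\frac{\lambda_j}{\lceil j/2\rceil}.$$
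The following lemma belongs to the theory developed in [2, 9, 14]. We include a proof.

**Lemma 7.** For a disc, $\mathcal D=0$. For an orientable surface of positive genus, $\mathcal D>0$.

*Proof.* Work on real functions of mean zero. Put $\mathcal N=|D|^{-1/2}\Lambda|D|^{-1/2}$ and $\mathcal J=|D|^{-1}\partial_x$. The operator $\mathcal J$ is orthogonal. Along the path $\Lambda_t=|D|+tK$, both $\mathcal D$ and $\log\det\mathcal N$ have derivative $\operatorname{Tr}(K\Lambda_t^{-1})$. Hence $\mathcal D=\log\det\mathcal N$.

For harmonic functions $u,v$,
$$\Big|\int_{\partial X}v\,du\Big|=\Big|\int_X dv\wedge du\Big|\le\|du\|\,\|dv\|.$$
This says $\langle\mathcal Jf,f'\rangle^2\le\langle\mathcal Nf,f\rangle\langle\mathcal Nf',f'\rangle$. Maximizing over $f'$ gives $\mathcal J^*\mathcal N^{-1}\mathcal J\le\mathcal N$. Thus $\det\mathcal N\ge1$, with equality exactly when these two operators coincide. By the equality case of Cauchy–Schwarz, that happens exactly when $*du$ is exact for every harmonic $u$. This holds on a disc.

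In positive genus, Hodge theory gives a nonzero closed and coclosed $1$-form $\theta$ whose pullback to the boundary vanishes. If every $*du$ were exact, then
$$0=\int_X\theta\wedge*du=\int_{\partial X}u\,{*\theta}$$
for all harmonic $u$. The holomorphic form $\theta+i*\theta$ would then vanish along the boundary, hence identically. This is a contradiction. ∎

For the surfaces of Section 3, $\mathcal D$ is continuous in $(b,\tau,R)$, because Lemma 3 makes the series uniformly convergent.

### 5.2 A disc satisfying (H)

Regard the unit disc conformally as a half-infinite cylinder. On the subdisc of radius $e^{-1}$, use the Cartesian conductivity $\operatorname{diag}(a,a^{-1})$, where $a=(1+t')/(1-t')$.

Rescale this subdisc to radius one. Polynomials in $z-t'\bar z$ are harmonic for this conductivity, and their real and imaginary parts are conjugate. For each $k\ge1$, one such polynomial has boundary values $z^k+(-t')^kz^{-k}$. This determines the DN operator of the subdisc.

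Transfer it through the remaining cylinder of length $1$. With $t=e^{-2}t'$ and $\epsilon_k=-(-t)^k$, the result is
$$\Lambda_Y\cos kx=k\frac{1+\epsilon_k}{1-\epsilon_k}\cos kx,\qquad \Lambda_Y\sin kx=k\frac{1-\epsilon_k}{1+\epsilon_k}\sin kx.$$
Equivalently,
$$R\,e_{\pm k}=\frac{2k\epsilon_k^2}{1-\epsilon_k^2}\,e_{\pm k}+\frac{2k\epsilon_k}{1-\epsilon_k^2}\,e_{\mp k}.\tag{16}$$

Choose $t$ so that $2t/(1-t)=t_1=h^6+\frac12h^7y_1$, where $y_1\in[-1,1]$. Then $t\sim h^6/2$ and $R=t_1M+O(h^{12})$. For $k\ge2$ the diagonal coefficient in (16) is at most $(\frac14+o(1))h^{24}$. The off-diagonal coefficient is $-(1+o(1))h^{12}$ for $k=2$, and $O(h^{18})$ for $k\ge3$.

Consequently, every filling whose operator is within $h^{25}$ of (16) satisfies (H). By (9), $H_1$ then has the sign of $y_1$ when $y_1=\pm1$.

Replace the conductivity by $\operatorname{diag}(a^\chi,a^{-\chi})$, where $\chi$ is a smooth cutoff close to the indicator function of the subdisc. By Lemma 1, this gives smooth disc fillings $Y(y_1)$ whose operators are within $h^{25}/3$ of (16). Here and below, uniformity over compact parameter sets follows by applying Lemma 1 along convergent sequences of parameters.

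### 5.3 Proof of Theorem 2

Fix a small $h$, and set to zero all $b_\eta$ other than the variables $b_{2\xi}$. In the flat part of $Y(y_1)$ outside its collar, replace a disc of radius $\rho$ by a scaled copy of a fixed one-holed torus. For $\rho=0$, make no change.

By Lemma 1, the resulting operator $R$ is continuous in $(y_1,\rho)$, including at $\rho=0$. Choose $\rho_1>0$ so that $R$ changes by less than $h^{25}/3$ for $\rho\le\rho_1$.

By Lemma 7, the minimum of $\mathcal D$ at $\rho=\rho_1$ over the compact set of parameters $(b,\tau,y_1)$ is a positive number $4\delta$. At $\rho=0$ we have $\mathcal D=0$. So there is $\rho_0\in(0,\rho_1)$ such that $\mathcal D<\delta$ for all parameters when $\rho=\rho_0$.

Given $g\ge1$, attach $g-1$ further handles at other points. By Lemma 1, they can be made so small that, uniformly in all parameters with $\rho\in[\rho_0,\rho_1]$, the operator $R$ changes by less than $h^{25}/3$ and $\mathcal D$ changes by less than $\delta$. Then $\mathcal D-2\delta$ is negative at $\rho_0$ and positive at $\rho_1$.

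Apply the Poincaré–Miranda principle to $H_1,\ \mathcal D-2\delta,\ B_\xi,\ T_\xi$ in the variables $y_1,\rho,b_{2\xi},\tau_\xi$. We obtain a surface of genus $g$ whose eigenvalues $\lambda_j$, $j\ge2$, do not depend on $g$. The equation $\mathcal D=2\delta$ then determines $\lambda_1$, also independently of $g$. ∎

### 5.4 Proof of Theorem 3

*Isospectrality.* Use the disc fillings $Y(y_1)$. Choose arbitrary signs $b_r=\pm1$ for odd $r\ge7$, and set the other unused $b_\eta$ to zero. For each choice, solve $H_1=B_\xi=T_\xi=0$ by the Poincaré–Miranda principle. All resulting discs have the same $\lambda_j$ for $j\ge2$. Since $\mathcal D=0$, they also have the same $\lambda_1$.

*Realization in the plane.* View each surface as the unit disc with coordinate $z=e^{-s+ix}$. As $h\to0$, its Beltrami coefficient tends to zero uniformly. By (4), it also tends to zero with all derivatives near the unit circle, on which it vanishes to infinite order. These statements are uniform in the parameters.

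Let $\Psi$ be the uniformizing map onto the standard disc that fixes $0$ and $1$, extended to the sphere by reflection. Compactness of normalized quasiconformal maps shows that $\Psi$ tends uniformly to the identity. Interior elliptic estimates give convergence in $C^\infty$ near the circle.

Let $F$ be holomorphic, with $F(0)=0$, $F'(0)>0$, $F'$ nowhere zero, and $|F'(e^{ix})|=|\partial_x\Psi^{-1}(e^{ix})|$. Then $F$ tends to the identity in $C^\infty$ on the closed disc. For small $h$ it is therefore an embedding onto a strictly convex domain. The map $F\circ\Psi$ is conformal and preserves boundary arc length. So this plane domain has DN operator $\Lambda$ in an arc-length coordinate.

*Non-congruence.* A congruence acts on arc length by $x\mapsto\pm x+\text{const}$. It therefore preserves the numbers $|\langle\Lambda e_j,e_{-j-1}\rangle|$.

Let $j\ge3$ and $r=2j+1$. Using (7) and (14) as in the derivation of (15), we get
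$$|\langle\Lambda e_j,e_{-j-1}\rangle|=\kappa_j'\big(h^8+h^{15}e^{-\sqrt r/2}b_r\big)+O\big(h^{16}j^Ne^{-4\sqrt j}\big),$$
where
$$\kappa_j'=2j(j+1)\int p_re^{-rs}ds\ge ce^{-2\sqrt r}.$$
Since $\frac52\sqrt2<4$, for small $h$ the term containing $b_r$ dominates the error for every $j\ge3$. The congruence class thus determines all the signs $b_r$, and there are continuum many choices of them. ∎

## 6. Proof of Theorem 4

Let $\Gamma=\{\pm I_2\}\times\{\pm1\}^{n-2}\subset O(n)$. The $\Gamma$-invariant polynomials form a free module over $\mathbb R[x_1^2,\dots,x_n^2]$ with basis $1,\ x_1x_2$. Their Hilbert series is $(1+z^2)/(1-z^2)^n$.

The decomposition of polynomials into harmonic polynomials times powers of $|x|^2$ is $\Gamma$-equivariant. The invariant harmonic polynomials therefore have Hilbert series
$$\frac{1+z^2}{(1-z^2)^{n-1}}=H(z^2),$$
where $H(z)=(1+z)/(1-z)^{n-1}$ is the Hilbert series of all harmonic polynomials.

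On the ball $B_2$ of radius $2$, harmonic polynomials of degree $2k$ have Steklov eigenvalue $k$. Hence $B_2/\Gamma$ has the eigenvalues $k=0,1,2,\dots$ with exactly the multiplicities of the unit ball. For $n\ge3$, the reflection in $x_3$ fixes boundary points, so the boundary of $B_2/\Gamma$ is singular. ∎

## References

1. T. Arias-Marco, E. Dryden, C. Gordon, A. Hassannezhad, A. Ray, E. Stanhope, *Spectral geometry of the Steklov problem on orbifolds*, arXiv:1609.05142.
2. M. Belishev, *The Calderon problem for two-dimensional manifolds by the BC-method*, SIAM J. Math. Anal. 35 (2003).
3. M. Camar-Eddine, P. Seppecher, *Closure of the set of diffusion functionals with respect to the Mosco-convergence*, Math. Models Methods Appl. Sci. 12 (2002).
4. B. Colbois, A. Girouard, C. Gordon, D. Sher, *Some recent developments on the Steklov eigenvalue problem*, arXiv:2212.12528.
5. Y. Colin de Verdière, *Construction de laplaciens dont une partie finie du spectre est donnée*, Ann. Sci. École Norm. Sup. 20 (1987).
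6. X. Dai, J. Yu, *Comparison between two analytic torsions on orbifolds*, arXiv preprint, 2014.
7. A. Girouard, L. Parnovski, I. Polterovich, D. Sher, *The Steklov spectrum of surfaces: asymptotics and invariants*, arXiv:1311.5533.
8. C. Gordon, P. Herbrich, D. Webb, *Steklov and Robin isospectral manifolds*, J. Spectr. Theory 11 (2021).
9. C. Guillarmou, L. Guillopé, *The determinant of the Dirichlet-to-Neumann map for surfaces with boundary*, arXiv:math/0701727.
10. T. Hu, J. Shi, Q. Tang, *Strictly convex Steklov-isospectral plane domains*, arXiv:2608.10557.
11. P. Jammes, *Prescription du spectre de Steklov dans une classe conforme*, Anal. PDE 7 (2014).
12. Y. Jin, Z. Wang, *Steklov spectral geometry for annular surfaces: inverse spectral results and isospectral compactness*, arXiv:2607.10108.
13. A. Jollivet, V. Sharafutdinov, *Steklov zeta-invariants and a compactness theorem for isospectral families of planar domains*, arXiv:1611.05919.
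14. D. Korikov, A. Kokotov, *The determinant of the Dirichlet-to-Neumann map for a surface with boundary and periods of holomorphic differentials on its double*, arXiv:2608.09737.
15. J. Lagacé, S. St-Amant, *Spectral invariants of Dirichlet-to-Neumann operators on surfaces*, arXiv:2003.02143.
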